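\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\W}{\mathcal W}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\GU}{{\rm GU}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GSO}{{\rm GSO}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\GSpin}{{\rm GSpin}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Spin $L$-functions and exceptional groups]{Spin $L$-functions, exceptional groups and\\ the local Langlands correspondence}
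\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field, with $p$ arbitrary. We compare the Langlands--Shahidi $\gamma$-factors of a generic representation with the Artin factors of its Fargues--Scholze parameter. Henniart and Lomel\'i proved equality for groups built from $\GL_1$ and $\GL_2$. We prove it for groups built from $\GL_n$, $\GU_n$, $\GSpin_n$ and $\GSO_{2n}$, for all $n$, and for the spin factor of $\GSp_6$. This includes the half-spin factors of $\GSO_{10}$, $\GSO_{12}$ and $\GSO_{14}$, which come from $E_6$, $E_7$ and $E_8$. The proof combines potential automorphy with a local-global compatibility theorem, including multiplicities, for the cohomology of Shimura varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $F$ be a finite extension of $\Q_p$, with Weil group $\W_F$. Let $H$ be a quasi-split almost simple group over $F$, and $P=LN$ a maximal parabolic subgroup. The action of ${}^LL$ on ${}^L\mathfrak n$ has irreducible constituents $r_1,r_2,\dots$. For each of them, Shahidi \cite{Sh1} defines a factor $\gamma(s,\tau,r_i,\psi)$, where $\tau$ is an irreducible generic representation of $L(F)$ and $\psi$ is a non-trivial character of $F$.

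Fargues and Scholze \cite{FS} attach to $\tau$ a semisimple parameter $\phi_\tau:\W_F\to{}^LL$. For general linear groups it is the semisimplification of the usual one. Artin $\gamma$-factors are insensitive to semisimplification, so the expected equality
\begin{equation}\label{main}
 \gamma(s,\tau,r_i,\psi)=\gamma(s,r_i\circ\phi_\tau,\psi)
\end{equation}
has a precise meaning for every pair $(H,L)$.

\subsection{} As an example, take $H$ of type $E_8$ and $L$ with derived group $\Spin_{14}$. There is a map $L\to\GSO_{14}\times\GL_1$ under which $r_1$ becomes a half-spin representation, of dimension $64$. Thus a generic representation $\pi$ of $\GSO_{14}(F)$ has a half-spin $\gamma$-factor. The transfer from $\SO_{14}$ to $\GL_{14}$ does not determine this factor, since it forgets twists by characters and the outer automorphism. Nor is a transfer to $\GL_{64}$ available. We prove \eqref{main} for every such $\pi$.

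\subsection{} Henniart and Lomel\'i \cite{HL} established \eqref{main} when all simple factors of $L$ have absolute rank one. Our result is the following.

\begin{theorem}\label{thm}
Let $\tau$ be an irreducible generic representation of $L(F)$, with supercuspidal support $(M,\sigma)$. Then \eqref{main} holds, except possibly in the following situations.
\begin{enumerate}
\item[(a)] $M$ has a simple factor of type $E_6$ or $E_7$.
\item[(b)] $H$ has absolute type $E$, the group $M$ has a simple factor of type ${}^2D_4$ or $D_n$ with $n\ge5$, and $\sigma$ is non-trivial on the kernel of the corresponding isogeny $\Spin\to\SO$.
\item[(c)] $M$ has a simple factor of type $C_n$ with $n\geq3$, and $r_i$ contains the standard $(2n+1)$-dimensional representation of its dual.
\end{enumerate}
\end{theorem}

There is no condition on $p$ or on ramification. All Levi subgroups of type $A$ are covered, but the main point is to go beyond general linear groups. In exceptional groups the theorem gives the following factors.
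\begin{center}
\begin{tabular}{lll}
$H$ & group & representation\\ \hline
$F_4$ & $\GSp_6$;\ \ $\GSpin_7$ & spin;\ \ primitive $\wedge^3$\\
${}^2E_6$ & $\GU_6$;\ \ non-split $\GSO_8$ & $\wedge^3$;\ \ spin\\
$E_6$, $E_7$, $E_8$ & $\GSO_{10}$, $\GSO_{12}$, $\GSO_{14}$ & half-spin\\
$E_7$, $E_8$ & $\GSO_{10}\times\GL_2$, $\GSO_{10}\times\GL_3$ & half-spin $\otimes$ standard
\end{tabular}
\end{center}

\subsection{Remark} We do not prove \eqref{main} in full. In situation (c) it is known with Arthur's parameter in place of $\phi_\tau$ \cite[Prop.~A.2.1]{AGIKMS}, and what we lack is the comparison of the two parameters. In (a) and (b) our method would need Shimura varieties which are not of abelian type and, in some cases, a base change preserving global genericity.

\subsection{Remark} For general linear groups, \eqref{main} for the exterior and symmetric squares is due to Henniart \cite{He} up to a root of unity, and to Cogdell, Shahidi and Tsai \cite{CST} exactly. Shankman \cite{Shk} and She \cite{She} treated the Asai and twisted square factors. Deng and She \cite{DS} have proved stability for the exterior cube of $\GL_6$. For standard representations of classical and spin groups see \cite{CKPSS,GT,HK,AGIKMS}. For ${\rm PGSp}_6$, Gan and Savin \cite{GS} use triality to construct parameters, up to a weak equivalence, which preserve spin factors. For positive characteristic see \cite{GL}.

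Daniels, van Hoften, Kim and Zhang \cite{DHKZ} identify $\phi_\tau$ with the classical parameter for unitary and special orthogonal groups. They also compare it with the cohomology of Shimura varieties, and their comparison is an isomorphism when the local Galois representation is multiplicity free. Spin representations of supercuspidal parameters need not be multiplicity free, and Theorem~\ref{lgc} below has no such hypothesis.

We use Arthur's classification \cite{Ar2}, directly and through \cite{KS1,KS2}. The results on which it was conditional are the subject of \cite{AGIKMS,HD}.

\subsection{} As in \cite{HL}, we compare two global functional equations. There the Galois side is an Artin representation, and one needs its automorphy. We start instead from a generic cusp form of very regular weight. Its Galois representation, composed with $r_1$, has distinct Hodge--Tate weights, because root spaces are one-dimensional. It is therefore potentially automorphic, and Taylor's argument with Brauer's theorem gives a functional equation. When $r_1$ is not essentially self-dual we work over a CM field. We isolate one place by highly ramified twists, as Harris did for Rankin--Selberg factors \cite{Har}. The stability needed for this is proved in \S\ref{LS}.

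This expresses $\gamma(s,\tau,r_1,\psi)$ through the restriction of a global Galois representation to $\W_F$. In \S\ref{minuscule} we identify that restriction with $r_1\circ\phi_\tau$. The multiplicities are recovered from the action of exterior powers of a Hecke operator on stable characters.

\section{LS method and highly ramified twists}\label{LS}

\subsection{Notation} Fix an odd prime $\ell\ne p$ and an isomorphism $\overline\Q_\ell\simeq\C$. We write $\Gamma_K$ for the absolute Galois group of a number field $K$. If $\rho$ is an $\ell$-adic representation of $\Gamma_K$ and $w\nmid\ell$ is a finite place, $\rho_w$ denotes the smooth semisimple representation of $\W_{K_w}$ with the same character as $\rho|_{\W_{K_w}}$.

\subsection{Properties of $\gamma$-factors}\label{props} We use the following facts. See \cite[Thm.~3.5, \S4]{Sh1} and \cite{Sh2} for the analytic side, and \cite[Thm.~I.9.6]{FS} and \cite{De} for the Galois side.
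\begin{enumerate}
\item[(i)] Both sides of \eqref{main} are unchanged when we pull back along a map $H'\to H$ inducing an isomorphism of adjoint groups and take any constituent, or conjugate $\tau$ by $L_{\rm ad}(F)$.
\item[(ii)] Their quotient is independent of $\psi$ and is unchanged by restriction of scalars. The character $\det(r_i\circ\phi_\tau)$, which governs the dependence on $\psi$, is determined by the central character of $\tau$.
\item[(iii)] Both sides are multiplicative under parabolic induction. They agree on constituents of principal series.
\item[(iv)] Each $r_i$, with its $\gamma$-factor, is the first representation for a quasi-split semisimple group $H_i$ with maximal Levi subgroup $L$, whose list is $r_i,r_{2i},\dots$. Up to a constant and the usual conventions on duals, the local coefficient $C_\psi(s,\tau)$ is $\prod_i\gamma(is,\tau,r_i,\psi)$.
\item[(v)] For a globally generic cuspidal representation $\mathcal T$ and large $S$,
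\[L^S(s,\mathcal T,r_i)=\prod_{w\in S}\gamma(s,\mathcal T_w,r_i,\Psi_w)\,L^S(1-s,\widetilde{\mathcal T},r_i).\]
\item[(vi)] Two representations of $\W_F$ with the same dimension and determinant have the same $\gamma$-factor after any sufficiently ramified twist.
\end{enumerate}

\subsection{Stability} Let $\delta$ be a non-trivial $F$-rational character of $L$. For $j\ge1$ choose a finite order character $\eta_j$ of $F^\times$ with $\eta_j(\exp x)=\psi(p^{-6j}x)$ for $x\in p^2\mathcal O_F$.

\begin{proposition}\label{stab}
Let $\tau_1,\tau_2$ be irreducible representations of $L(F)$, generic for the same character and with the same central character. For large $j$,
\[\gamma(s,\tau_1\otimes\eta_j\delta,r_1,\psi)=\gamma(s,\tau_2\otimes\eta_j\delta,r_1,\psi).\]
\end{proposition}

Stability is usually approached through Bessel functions \cite{CPSS,CST,DS}. We use instead eigenvectors of small subgroups, in the manner of Howe, Rodier and M\oe glin--Waldspurger \cite{MW}; compare also \cite{NV}.

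\begin{proof}
Here we identify groups with their $F$-points. Put $t=p^{-6j}$. By (ii) and (iv) it is enough to prove the assertion for the local coefficient of any semisimple $H$, with the additive character $x\mapsto\psi(tx)$.

Let $B=TU$ be the Borel subgroup, put $U_L=U\cap L$, and denote opposite subgroups by a bar. Using the Killing form, set $\theta_Y(\exp Z)=\psi(t\langle Y,Z\rangle)$. The generic character of $U$ is $\theta_e$, where $e$ is a sum of root vectors for the negative simple roots. Let $e_L$ be its component in $\mathfrak l$. Let $\dot w$ be Shahidi's representative of the Weyl element with $\dot w^{-1}U\dot w=U_L\bar N$. Then
\[e\in e_L+\bar{\mathfrak n},\qquad e':=\Ad(\dot w^{-1})e\in e_L+\mathfrak n.\]
Let $\tau$ be $\tau_1$ or $\tau_2$, and let $\lambda$ be a Whittaker functional for $t=1$. With $a=2\rho^\vee(p^{-3j})$, the functional $\lambda_t=\lambda\circ\tau(a)$ is Whittaker for $\theta_{e_L}$. For $f\in\Ind_P^H(\tau_s\otimes\eta_j\delta)$, put $Jf(g)=\int_{\bar N}f(\bar ng)\,d\bar n$. Up to a sign depending only on the central character, the local coefficient $C$ is defined by
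\begin{equation}\label{lc}
\int_{\bar N}\lambda_t(f(\bar n))\theta_{e'}(\bar n)^{-1}d\bar n
=C\int_N\lambda_t(Jf(n\dot w))\theta_e(n)^{-1}dn .
\end{equation}

\smallskip\noindent{\bf 1)} Let $X$ be the central element of $\mathfrak l$ representing $d\delta$. Its centralizer is $L$. Put $Y_0=X+e_L$. Since ${\rm ad}\,Y_0$ is invertible on $\mathfrak n$ and on $\bar{\mathfrak n}$, there are $n_0\in N$ and $\bar n_0\in\bar N$ with
\[\Ad(n_0)(X+e')=Y_0,\qquad \Ad(\bar n_0)Y_0=X+e.\]
The conjugate elements $\Ad(\dot w)(X+e')$ and $X+e$ both lie in $e+\mathfrak b$. By Kostant's section theorem, some $u\in U$ carries the first to the second. So $\bar n_0^{-1}u\dot wn_0^{-1}$ centralizes $Y_0$, and therefore lies in $Z_L\bar U_L$. Writing $u\in U_Ln_1$ with $n_1\in N$, we obtain
\begin{equation}\label{point}
 n_1\dot w\in\bar N\,l_0\,n_0\qquad\text{for some } l_0\in U_LZ_L\bar U_L .
\end{equation}
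None of these elements depends on $j$.

\smallskip\noindent{\bf 2)} Fix a lattice $\Lambda\subset\mathfrak h$ adapted to the root decomposition, and put $Q=\exp(p^{4j}\Lambda)$. For large $j$ this is a group with Iwahori decompositions. As $tp^{8j}\to0$, the function $\theta_Y$ is then a character of $Q$ for all $Y$ in any fixed bounded set.

Choose $v_0\in\tau$ with $\lambda(v_0)=1$. Let $L_0=\exp\Lambda_0$ be a compact open subgroup of $L$ fixing the chosen vectors of both $\tau_1$ and $\tau_2$. For large $j$ the vector $\tau(a^{-1})v_0$ is fixed by $Q\cap T\bar U_L$. Hence the average
\[v=\int_{Q\cap U_L}\theta_{e_L}(x)^{-1}\tau(xa^{-1})v_0\,dx\]
transforms under $Q\cap L$ by $\theta_{e_L}$. Put $W(l)=\lambda_t(\tau(l)v)$, so that $W(1)=1$.

Let $l$ range over a compact subset of the open set $\Omega=U_LZ_L(T\cap L_0)\bar U_L$. For large $j$ and $x\in Q\cap U_L$, we can write $lx=u_1zt_1\bar u_1\in\Omega$ with $\bar u_1$ bounded. Then $a\bar u_1a^{-1}\in L_0$, and
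\[\lambda(\tau(alxa^{-1})v_0)=\theta_{e_L}(u_1)\,\omega_\tau(z).\]
So on this compact set $W$ is the same function for $\tau_1$ and $\tau_2$.

Let $f$ be the section supported on $PQ$ with $f(x)=\theta_{X+e'}(x)v$ for $x\in Q$. It is well defined by the choice of $\eta_j$. The left side of \eqref{lc} equals ${\rm vol}(Q\cap\bar N)$.

\smallskip\noindent{\bf 3)} We claim that the support of $Jf$ in $\bar P\backslash H$ shrinks to $\bar Pn_0$ as $j\to\infty$, uniformly in $s$. Suppose $Jf(g)\neq0$, with $g$ in a fixed compact set of representatives, and put $Y=\Ad(g)(X+e')$. The group $gQg^{-1}$ contains $Q'=\exp(p^{4j+c}\Lambda)$ for a constant $c$, and $Jf(g)$ transforms under $Q'\cap\bar P$ by $\theta_Y$.

So $\theta_Y$ is trivial on $Q'\cap\bar N$, and the component $Y_{\mathfrak n}$ tends to $0$. Moreover $\theta_{Y_{\mathfrak l}-X}$ occurs in $\tau|_{Q'\cap L}$. The translates of $v_0$ span $\tau$, so this character is trivial on $Q'\cap lL_0l^{-1}$ for some $l\in L$. Taking dual lattices in $\mathfrak l$ gives
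\[Y_{\mathfrak l}-X\in p^{2j-c}(\Lambda\cap\mathfrak l)^\perp+p^{6j}\Ad(l)\Lambda_0^\perp .\]
Thus the homogeneous invariant polynomials of positive degree tend to $0$ on $Y_{\mathfrak l}-X$. For a limit point $g$ we find $\Ad(gn_0^{-1})Y_0\in X+\mathcal N+\bar{\mathfrak n}$, where $\mathcal N$ is the nilpotent cone of $\mathfrak l$. Comparing semisimple parts gives $\Ad(gn_0^{-1})X\in\Ad(\bar N)X$. Hence $g\in\bar Pn_0$, as claimed.

\smallskip\noindent{\bf 4)} By the claim and \eqref{point}, only $n$ near $n_1$ contribute to the right side of \eqref{lc}. For these, $n\dot w\in\bar Nln'$ with $l$ near $l_0$ and $n'\in N$ near $n_0$. In the integral defining $Jf(n')$, only $\bar n\in Pn'Qn'^{-1}$ contribute. These $\bar n$ form a compact set near $1$, and $\bar nn'\in Nl'(Q\cap\bar N)$ with $l'$ near $1$.

The integral on the right of \eqref{lc} is therefore an integral over a compact set of $W(ll')$ times a function independent of $\tau$, with $ll'$ near $l_0\in\Omega$. By {\bf 2)} it is the same for $\tau_1$ and $\tau_2$. The left side is also the same, and is not zero.
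\end{proof}

\subsection{Isolating one place} Let $(H,L)$ be defined over a number field $K$, with $H$ simply connected. From now on $\delta$ is the sum of the fundamental weights of the simple roots outside $L$. Twisting by $\eta\delta$ then twists $r_1\circ\phi$ by $\eta$.

\begin{proposition}\label{compare}
Let $\mathcal T$ be a globally generic cuspidal representation of $L(\A_K)$. For the finite places $w\nmid\ell$, let $R_w$ be representations of $\W_{K_w}$ of dimension $\dim r_1$ such that:
\begin{enumerate}
\item $R_w\simeq r_1\circ\phi_{\mathcal T_w}$ for almost all $w$;
\item the $\det R_w$ are the components of a Hecke character;
\item for every finite order Hecke character $\eta$ and all large $S$,
\[L^S(s,R\otimes\eta)=\prod_{w\in S}\gamma_w(s,\eta_w)\,L^S(1-s,R^\vee\otimes\eta^{-1}),\]
where $\gamma_w$ depends only on $\eta_w$, and is $\gamma(s,R_w\otimes\eta_w,\Psi_w)$ for finite $w\nmid\ell$.
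\end{enumerate}
Let $v\mid p$ be a place at which $L$ remains maximal. Then $\gamma(s,\mathcal T_v,r_1,\Psi_v)=\gamma(s,R_v,\Psi_v)$.
\end{proposition}

\begin{proof}
Put $c_w(\eta_w)=\gamma(s,\mathcal T_w\otimes\eta_w\delta,r_1,\Psi_w)/\gamma_w(s,\eta_w)$. By (iii) there is a finite set $S_0\ni v$ outside which $c_w(\eta_w)=1$ for every $\eta_w$, ramified or not. By (v), $\prod_{w\in S_0}c_w(\eta_w)=1$. The Grunwald--Wang theorem provides $\eta$ equal to $\eta_j$ at $v$ and trivial at the other places of $S_0$. Comparing with $\eta=1$, we get $c_v(1)=c_v(\eta_j)$.

Let $\tau_0$ be a constituent of a principal series with the same central character and generic character as $\mathcal T_v$. By (1) and (2), $\det R$ is the Hecke character predicted by the central character of $\mathcal T$. So $\det R_v=\det(r_1\circ\phi_{\tau_0})$. For large $j$, Proposition~\ref{stab} and (vi) allow us to replace $\mathcal T_v$ by $\tau_0$ and $R_v$ by $r_1\circ\phi_{\tau_0}$ in $c_v(\eta_j)$. Then (iii) gives $c_v(\eta_j)=1$.
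\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{proof}

\subsection{}\label{cases} By (i)--(iv) we may assume that $\tau$ is supercuspidal, that $i=1$, and that $H$ is absolutely almost simple and simply connected. These reductions create none of the excluded situations. Inspection of the Dynkin diagrams leaves three cases.
\begin{enumerate}
\item[(A)] All factors of $L_{\rm der}$ are restrictions of scalars of groups $\SL_n$, apart from a possible factor $\Spin_{10}$ or $\Spin_{14}$ when $H$ is split of type $E$.
\item[(B)] $(H,L_{\rm der})$ is $(F_4,\Sp_6)$, $(F_4,\Spin_7)$, $({}^2E_6,\SU_6)$, $({}^2E_6,{}^2\Spin_8)$ or $(E_7,\Spin_{12})$.
\item[(C)] $H$ is classical, $L_{\rm der}$ has a factor $\SU_n$, $\Spin_m$ ($m\geq 5$) or $\Sp_4$, and $r_1$ is the Rankin--Selberg representation for this factor and a general linear group.
\end{enumerate}
For unitary $H$, case (C) follows from \cite[Prop.~A.2.1]{AGIKMS} and \cite[Thm.~II]{DHKZ}. We set it aside.

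\subsection{}\label{iota} We form a group $G$ with $G_{\rm ad}=L_{\rm ad}$, one factor at a time. Replace $\SL_n$ by $\GL_n$, $\SU_6$ by $\GU_6$, and $\Sp_6$ by $\GSp_6$. Replace $\Spin_{2n}$ by $\GSO_{2n}$ in cases (A) and (B). Replace every other $\Spin_m$, including $\Sp_4=\Spin_5$, by $\GSpin_m$.

Let $\alpha$ be an absolute simple root outside $L$, with field of definition $E$. Then $L=L_{\rm der}\rtimes D$, where $D=\Res_{E/F}\GL_1$ is embedded by $\alpha^\vee$. The image of $\alpha^\vee$ in $G_{\rm ad}$ lifts to a cocharacter $\mu$ of $G$ over $E$. Indeed, the centre of each factor of $G$ is an induced torus, except for $\GSpin_{2n}$, where $\alpha^\vee$ already gives a cocharacter of $\SO_{2n}$. We obtain
\[\iota:L\longrightarrow G\times D .\]
The same construction works over a number field.

The kernel of $\iota$ is trivial, or is that of $\Spin_{2n}\to\SO_{2n}$. As (b) is excluded, $\tau$ is a representation of $\iota(L(F))$. This subgroup is normal, and together with the centre it generates a subgroup of finite index. So $\tau$ is a constituent of $(\pi\boxtimes\chi)\circ\iota$, for a generic supercuspidal representation $\pi$ of $G(F)$ and a character $\chi$ of $E^\times$. Moving an unramified twist into $\chi$, we assume that the central character of $\pi$ has finite order. Let $V$ be the representation of $\widehat G\rtimes\W_E$ with extreme weight $\mu$. Then
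\begin{equation}\label{r1}
 r_1\circ\phi_\tau=\Ind_{\W_E}^{\W_F}\bigl((V\circ\phi_\pi)\otimes\chi\bigr).
\end{equation}
The weights of $V$ correspond to coroots of $H$, so they have multiplicity one.

\subsection{}\label{good} Until \S\ref{end}, $k\ne\Q$ is a totally real field and $G$ is one of the quasi-split groups
\[\GU_n,\qquad \GSp_6,\qquad \GSpin_m\ (m\ge5),\qquad \GSO_{2n}\ (4\le n\le7)\]
over $k$. We require that $G(k_\infty)$ have discrete series. Thus the splitting field is CM for $\GU_n$ and for type $D_n$ with $n$ odd, and is totally real otherwise. We take $\GSO_{12}$ split and $\GSO_8$ non-split. Let $Z$ be the connected centre, and $\omega$ a finite order Hecke character of $Z$ which is trivial at infinity.

Let $\xi$ be an irreducible algebraic representation of $\Res_{k/\Q}G_{\rm ad}$. We always take its highest weight far from the walls and outside finitely many affine hyperplanes, as the arguments below require. Call a cuspidal representation $\Pi$ of $G(\A_k)$ \emph{good} if:
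\begin{itemize}
\item it is globally generic, $Z$ acts by $\omega$, and $\Pi_p$ is supercuspidal;
\item $\Pi_\infty$ is a discrete series with the infinitesimal character of $\xi$;
\item unless $G=\GU_2$, it is Steinberg at a place $v_1\nmid p\ell$ where $G$ splits.
\end{itemize}

\begin{lemma}\label{glob}
Let $\pi_p$ be a generic supercuspidal representation of $G(k\otimes\Q_p)$ on which $Z$ acts by $\omega_p$. Let $v_1,v_2\nmid p\ell$ be distinct places where $G$ splits and $\omega$ is trivial. There is a good $\Pi$ with $\Pi_p=\pi_p$, unramified outside $p$, $v_1$, $v_2$ and the places where $G$ or $\omega$ ramifies.
\end{lemma}

\begin{proof}
This is a variant of \cite[Thm.~16.3.2]{SV}. By weak approximation, choose a generic character $\Psi_U$ of $[U]=U(k)\backslash U(\A_k)$ for which $\pi_p$ is generic. Let $\pi_\infty$ be the $\Psi_U$-generic discrete series attached to $\xi$. It is integrable because $\xi$ is far from the walls.

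We choose functions $h_w$ of positive type, transforming under $Z$ by $\omega^{-1}$, with $\int_{U(k_w)}h_w\Psi_U>0$. At $p$ and $\infty$ take conjugates of diagonal matrix coefficients of $\pi_p$ and $\pi_\infty$, finite under a maximal compact subgroup. Genericity lets us make these integrals non-zero. At other $w\ne v_1$ take $h_w$ supported on $Z\mathsf K_w$ and equal to $1$ on $\mathsf K_w$. Here $\mathsf K_w$ is a compact open subgroup with $\Psi_U$ trivial on $U\cap\mathsf K_w$, hyperspecial whenever $G$ and $\omega$ are unramified. At $v_2$ we then shrink $\mathsf K_{v_2}$ to the subgroup of elements lying in $U$ modulo $\varpi^n$.

For $h=\prod h_w$, consider
\[B_n(h_{v_1})=\int_{[U]^2}\sum_{g\in G(k)/Z(k)}h(x^{-1}gy)\,\Psi_U(x^{-1}y)\,dx\,dy .\]
The sum converges absolutely and locally uniformly. Spectrally, $B_n$ is a sum of positive functionals. They are indexed by generic cuspidal representations having all the required properties away from $v_1$. As $n\to\infty$ only $g\in U(k)$ survive. By dominated convergence, $B_n(h_{v_1})$ tends to $c\int_{U(k_{v_1})}h_{v_1}\Psi_U$ with $c>0$. For $\GU_2$ this finishes the proof.

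In rank at least $2$, the Steinberg representation is isolated in the unitary dual of $(G/Z)(k_{v_1})$. This follows from property (T), since the Iwahori--Matsumoto involution preserves unitarity \cite{BC}. So there is a self-adjoint element $z$ of the Iwahori--Hecke algebra which acts by $1$ on the Iwahori-fixed line of the Steinberg representation, and has norm at most $1/2$ in every other irreducible unitary representation. Choose the Iwahori subgroup so that the Whittaker functional is non-zero on that line.

If the Steinberg representation occurred in no $B_n$, we would get $\int_Uz^{2j}\Psi_U=O(4^{-j})$. But it occurs discretely in $L^2(ZU\backslash G,\Psi_U)$, so these integrals are bounded below by a positive constant.
\end{proof}

\subsection{}\label{galois} Call a weakly compatible system over a totally real or CM field \emph{good} if it is pure, regular, polarized and totally odd, in the sense of \cite[\S\S2.1, 5.1]{BLGGT}. The last two conditions ask, for each complex conjugation $c$, for a non-degenerate \emph{symmetric} pairing with
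\begin{equation}\label{pol}
\langle\rho(g)x,\rho(cgc)y\rangle=m(g)\langle x,y\rangle,
\end{equation}
where $m$ is a character. A regular algebraic polarized cuspidal representation of $\GL_n$ is essentially tempered at finite places. It has a good system, compatible with the local Langlands correspondence \cite[Thm.~2.1.1]{BLGGT}. For good $\Pi$ we use the following results.

\smallskip\noindent{\bf 1)} For $\GU_n$, the restriction of $\Pi$ to ${\rm U}_n$ has a base change $\Pi^{\GL}$, compatible at split and archimedean places \cite[Cor.~5.3]{La2}. It is cuspidal if $\Pi$ is square integrable at a split place, as will always be the case. For $n=6$ the Zariski closure of the Galois image contains $\SL_6$. Indeed, it is reductive and contains a regular unipotent element, coming from $v_1$. So it either contains $\SL_6$ or lies in $\GSp_6$, and the Hodge--Tate weights exclude the latter.

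\smallskip\noindent{\bf 2)} For $\GSpin_m$, there is a transfer $\Pi^{\GL}$ by the standard representation, compatible at infinity. It is an isobaric sum of cuspidal representations, each self-dual up to $\omega$ \cite{AS}. These are regular algebraic up to twist, so we get a Galois representation. For $m=2n+1$ its multiplier is totally odd, and \eqref{pol} shows that it takes values in $\GSp_{2n}$.

\smallskip\noindent{\bf 3)} For $\GSp_6$, and for $\GSO_{2n}$ with $n$ odd or with $G$ split, Kret and Shin \cite[Thm.~A]{KS1}, \cite[Thm.~A]{KS2} attach to a twist of $\Pi$ representations $\rho:\Gamma_k\to{}^LG$, for all coefficient primes. They match almost all Satake parameters. They are de Rham with Hodge--Tate cocharacters given by $\xi$, crystalline outside a fixed finite set, and totally odd. Genericity is not needed here. For $\GSO_{2n}$ and our $\xi$, the projective image over the splitting field is Zariski dense in ${\rm PSO}_{2n}$, by (A5) of \cite{KS2}.

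\smallskip In {\bf 3)}, and in {\bf 2)} for odd $m$, oddness means that $\Ad\rho(c)$ is an involution of $\widehat G_{\rm der}$ which inverts a maximal torus. On any irreducible representation of $\widehat G$ this gives a pairing \eqref{pol}, canonical up to a scalar. The highest weight line is not isotropic, so the pairing is symmetric. Purity follows from that of the standard representation. Hence every irreducible representation of $\widehat G$ with weights of multiplicity one gives a good system over the splitting field, for $\xi$ outside finitely many hyperplanes.

\subsection{} For $n$ odd, the group $\GSO_{2n}$ over $k$ is not split and does not come from a Levi subgroup in type $E$. So we need a base change which remains globally generic.

\begin{lemma}\label{bc}
Let $G=\GSO_{2n}$ with $n=4,5,7$, let $K$ be its splitting field, and let $\Pi$ be good. Then $\Pi$ has a cuspidal weak base change $\Pi_K$ to $G(\A_K)$ with the following properties.
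\begin{enumerate}
\item If $n=4$, it is Steinberg above $v_1$ and cohomological of weight $\xi\otimes\xi$.
\item Suppose that $n$ is odd, that $K/k$ is unramified at finite places, and that $\Pi$ is unramified at inert places. Then $\Pi_K$ has the same components as $\Pi$ at split finite places, and it is globally generic.
\end{enumerate}
\end{lemma}

\begin{proof}
Take test functions $f$ on $G(\A_k)$ which are Euler--Poincar\'e functions at $v_1$ and $\infty$. At inert places where the data are unramified, take them in the image of spherical base change. At the remaining non-split finite places, take idempotents of small open subgroups. Such an $f$ is the transfer of a function $\tilde f$ on $G(\A_K)$ \cite[Ch.~3, App.~A]{La1}.

Labesse's comparison \cite[Ch.~4]{La1} equates the twisted discrete trace of $\tilde f$ with a non-zero multiple of the discrete trace of $f$, provided that the non-principal endoscopic terms vanish. The function at the split place $v_1$ kills the terms whose $\kappa$ is not central. The central ones are indexed by $\widehat H^0({\rm Gal}(K/k),Z(\widehat G))$. This group is trivial, since $Z(\widehat G)=\C^\times\times\{\pm1\}$ with action $(z,\epsilon)\mapsto(z\epsilon,\epsilon)$.

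As $\xi$ is regular, the representations contributing to the trace of $f$ are discrete series at infinity and Steinberg at $v_1$. They all occur with the same sign. Linear independence of characters then gives $\Pi_K$, with the stated components. In case (2) it is unramified at inert places. It is cuspidal because it has a Steinberg component.

It remains to prove genericity in (2). By density of the Galois image, $\Pi_K$ has no self-twist by a non-trivial character of the similitude factor. For $\varphi\in\Pi_K$, consider
\[g\longmapsto\int_{\SO_{2n}(K)\backslash\SO_{2n}(\A_K)}|\varphi(hg)|^2dh\]
as a function on $\A_K^\times/K^\times\A_K^{\times2}$. Its non-trivial Fourier coefficients vanish, so it is constant. Hence restriction of forms to $\SO_{2n}(\A_K)$ is injective on $\Pi_K$.

The Arthur parameter of this restriction is the base change of the transfer of $\Pi$ to $\GL_{2n}$. It is cuspidal, again by density of the Galois image, and it is tempered at finite places. So $\Pi_K$ is generic at all finite places. At inert places this holds because unitary unramified principal series of a split group with connected centre are irreducible.

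Let $\Pi^\flat$ be a constituent of the restriction which is $\Psi_U$-generic at all finite places. Descent \cite{GRS} gives a globally $\Psi_U$-generic cuspidal representation $\Pi_0$ with the same parameter. Let $\Pi_0'$ be its conjugate by the pinned outer automorphism. The two are not isomorphic, since some Satake parameter has no eigenvalue $\pm1$.

A tempered packet has only one $\Psi_U$-generic member up to outer automorphism \cite{At}, and complex packets are singletons. So $\Pi^\flat$, $\Pi_0$ and $\Pi_0'$ lie in one orbit under the local outer automorphisms. The total multiplicity of this orbit is $2$ \cite[Thm.~1.5.2]{Ar2}. Therefore the space of $\Pi^\flat$ is that of $\Pi_0$ or of $\Pi_0'$, and $\Pi_K$ is globally generic.
\end{proof}

\subsection{} Let $V_0$ be one of the following minuscule representations of $\widehat G$, up to a character: the exterior cube for $\GU_6$, normalized to be defined over $k$; the spin representation for $\GSp_6$; the standard representation for $\GSpin_m$; a half-spin representation for $\GSO_{2n}$. Let $\mu_0$ be its highest weight, $k'$ the field of definition of $\mu_0$, and $d=\langle2\rho,\mu_0\rangle$.

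\begin{theorem}\label{lgc}
For good $\Pi$ there is an $\ell$-adic representation $\rho_0$ of $\Gamma_{k'}$ such that
\begin{equation}\label{match}
 \rho_{0,w}\simeq(V_0\circ\phi_{\Pi_v})|_{\W_{k'_w}}\otimes|\cdot|^{-d/2}\qquad(w\mid v)
\end{equation}
for almost all $w$, and for every $w\mid p$. For $\GU_6$, $\GSp_6$ and $\GSO_{2n}$ it belongs to a good system.
\end{theorem}

Except for $\GU_6$, everything but the assertion at $p$ is contained in \S\ref{galois}; for $\GSO_8$ we apply it to $\Pi_K$. The rest is proved in \S\ref{minuscule}.

\begin{lemma}\label{pa}
Let $\rho$ belong to a good system over $K'$, let $\mathcal X$ be any Hecke character of $K'$, and let $K$ be a subfield of $K'$. The localizations of $\Ind_{K'}^K(\rho\otimes\mathcal X)$ satisfy conditions {\rm(2)} and {\rm(3)} of Proposition~\ref{compare}.
\end{lemma}

\begin{proof}
By Patrikis and Taylor \cite[Thm.~2.1]{PT}, a good system is a sum of systems which become automorphic over a finite Galois extension. Brauer's theorem and solvable descent, as in the proof of \cite[Cor.~2.2]{PT}, give $\rho=\sum n_j\Ind_{K_j}^{K'}\rho_j$. Here each $\rho_j$ corresponds at all finite places prime to $\ell$ to a cuspidal representation of a general linear group over $K_j$.

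Twist these cuspidal representations by $\mathcal X$ and $\eta$, composed with norms, and multiply their functional equations. Inductivity of local factors gives (3), since the product of the Langlands constants over all places is $1$. Their central characters give (2).
\end{proof}

\subsection{End of the proof}\label{end} We return to the notation of \S\ref{iota}. Choose a totally real field $k_0$ with $k_0\otimes\Q_p=F$, and a real quadratic field $k_1\not\subset k_0$ split at $p$. Put $k=k_0k_1$, so that $k\otimes\Q_p=F\times F$. We impose the same local data at both places, and call one of them $v$.

In each case we globalize $H$, $L$ and $\iota$. We also globalize $\chi$ to a Hecke character $\mathcal X$, and $\pi$ to a globally generic cuspidal representation. Pulling back forms along $\iota$ gives a globally generic cuspidal representation $\mathcal T$ of $L$. By (i) we may replace $\tau$ by $\mathcal T_v$. By Proposition~\ref{compare}, it then suffices to find a family $(R_w)$ whose member at $v$ is \eqref{r1}.

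\smallskip\noindent{\bf Case (A).} Let $K=kK_0$, with $K_0$ imaginary quadratic and split at $p$. If $G$ has a factor $\GSO_{2n}$, we make the choices in the following order. First globalize the central character of that factor of $\pi$ to a totally even finite order character $\omega_0$ over $k_0$. Then take $K_0$ split at the primes where $\omega_0$ ramifies. Then take $k_1$ with the same completions as $K_0$ at the primes ramified in $K_0$. Finally take $\omega=\omega_0\circ N_{k/k_0}$, and $v_1,v_2$ split in $K$. Lemmas~\ref{glob} and~\ref{bc}(2) now globalize this factor of $\pi$ over $K$.

The form $H$ is defined by an extension of $F$ of degree at most $3$. Globalize it to a totally real extension $l/k$ of the same degree, and take the resulting group over $K$. Its linear factors are groups $\GL_n$ over $K$ or $Kl$. We globalize the corresponding factors of $\pi$ by Lemma~\ref{glob} for $\GU_n$, followed by \S\ref{galois}~{\bf 1)}.

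Let $K'$, equal to $K$ or $Kl$, be the field of definition of $\alpha$. Composing the Galois representations of the factors with $V$ gives a system $\rho$ over $K'$. It is built from good systems by Schur functors, duals, tensor products, restriction, and tensor induction from $Kl$ to $K$. These operations preserve purity. They also preserve symmetric pairings \eqref{pol}; for tensor induction this uses that complex conjugations fix every embedding of $l$. The weights of $V$ have multiplicity one, and the weights $\xi$ can be chosen independently for all factors and real places. So we may assume that $\rho$ is regular, hence good.

Take $R=\Ind_{K'}^K(\rho\otimes\mathcal X|\cdot|^b)$, where $b$ restores the unitary normalization of $\rho$. Lemma~\ref{pa} applies. At the chosen place above $v$, the family $R$ gives \eqref{r1}, by local-global compatibility for $\GL_n$ and Theorem~\ref{lgc}.

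\smallskip\noindent{\bf Case (B).} We work over $k$. For ${}^2E_6$ we globalize the splitting field to a CM extension if $G=\GU_6$, and to a totally real one if $G=\GSO_8$. Take $\Pi$ from Lemma~\ref{glob}. Except for $\GSpin_7$ we have $V=V_0$, and we apply Lemma~\ref{pa} to $\rho_0$. For $\GSpin_7$, Theorem~\ref{lgc} and the central character show that $\rho_{0,v}\otimes|\cdot|^{5/2}$ and $\phi_\pi$ are conjugate in $\GSp_6$. We apply Lemma~\ref{pa} to $V\circ\rho_0$, which is good by \S\ref{galois}.

\smallskip\noindent{\bf Case (C).} Here $G=\GL_a\times\GSpin_m$. We work over $k$, with a form of $\GSpin_m$ as in \S\ref{good}. Globalize the second factor of $\pi$ to a good $\Pi$, and the first to any cuspidal representation $\Sigma$. When $H$ is symplectic, replace $\Pi^{\GL}$ by the transfer to $\GL_5$ of the restriction of $\Pi$ to $\Sp_4$ \cite{CKPSS}.

Let $R_w$ be the semisimplified tensor product of the parameters of $\Sigma_w$ and $\Pi^{\GL}_w$, with the duals and the Hecke character twist prescribed by $V$ and $\mathcal X$. Condition (3) is the Rankin--Selberg functional equation. The parameter of $\Pi^{\GL}_v$ is computed by the Galois representation of $\Pi^{\GL}$. So Theorem~\ref{lgc} shows that $R_v$ is \eqref{r1}. \qed

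\section{Consequences}

\subsection{LS-representations} Following \cite{HL}, an \emph{LS-representation} of ${}^LG$ is one of the form $r_i\circ{}^L\iota$, where $\iota:L\to G$ induces an isogeny of derived groups. Its $\gamma$-factors are defined by pulling back to $L$.

\begin{corollary}\label{cor}
Let $G$ be a product of restrictions of scalars of quasi-split groups $\GL_n$, $\GU_n$, $\GSpin_n$ and $\GSO_{2n}$, and let $r$ be an LS-representation. Alternatively, let $G=\GSp_6$ and let $r$ be the spin representation. Then
\[\gamma(s,\pi,r,\psi)=\gamma(s,r\circ\phi_\pi,\psi)\]
for every irreducible generic representation $\pi$ of $G(F)$.
\end{corollary}

\begin{proof}
Situations (a) and (c) do not occur. In situation (b), $\alpha^\vee$ projects to a half-spin coweight of the factor of $L$ of type $D$. That coweight does not lift to $\GSpin_{2n}$. So the corresponding factor of $G$ is $\GSO_{2n}$, and $\pi\circ\iota$ is trivial on the kernel in question.
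\end{proof}

\subsection{$L$-functions and $\varepsilon$-factors} These depend on the monodromy operator, which $\phi_\pi$ does not record.

\begin{corollary}
In Corollary~\ref{cor}, suppose that $\pi$ is tempered. Let $\phi$ be a tempered Langlands parameter whose semisimplification is $\phi_\pi$. Then
\[L(s,\pi,r)=L(s,r\circ\phi),\qquad \varepsilon(s,\pi,r,\psi)=\varepsilon(s,r\circ\phi,\psi).\]
\end{corollary}

\begin{proof}
By definition, $L(s,\pi,r)^{-1}$ is the normalized numerator of the $\gamma$-factor. The same holds on the Galois side, since $L(s,r\circ\phi)$ and $L(1-s,r^\vee\circ\phi)$ have no common pole. The equality of $\varepsilon$-factors follows.
\end{proof}

\section{Minuscule representations}\label{minuscule}

We now complete the proof of Theorem~\ref{lgc}. We write $V$ for $V_0$ and put $\nu=\dim V$.

\subsection{Hecke operators} The argument of this subsection is local. It rests on the character formula of Hansen, Kaletha and Weinstein \cite{HKW}, which Fu \cite{Fu} and Hansen \cite{Ha} have applied to questions of stability.

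Let $\mathsf G=\Res_{k/\Q}G\otimes\Q_p$, and let $E$ now be a completion of $k'$ above $p$. Then $V$ is a representation of $\widehat{\mathsf G}\rtimes\W_E$. For $b\in B(\mathsf G)$, let $i_b$ be the inclusion of the corresponding stratum of ${\rm Bun}_{\mathsf G}$, with group $\mathsf G_b$. Consider $\overline\Q_\ell$-sheaves supported on finitely many strata. Call one \emph{admissible} if its stalks are admissible complexes, and \emph{finite} if they have finite length. The Hecke operators $T_W$ commute with direct sums and preserve both classes, since they preserve ULA objects and compact objects \cite[\S VII.7, Thm.~IX.2.2]{FS}.

Consider pairs $(b,\pi)$, with $\pi$ an irreducible representation of $\mathsf G_b(\Q_p)$ on which $Z$ acts by $\omega_p$. Let $\mathscr K$ be the space of their formal linear combinations involving finitely many $b$, and finitely many $\pi$ in each Bernstein component. The $T_W$ act on $\mathscr K$ term by term, through the sheaves $i_{b!}\pi$. For $g\in\W_E$, define $T_{V,g}$ by weighting each generalized eigenspace of $g$ on $T_Vi_{b!}\pi$ by its eigenvalue. These operators commute with the projection $x\mapsto x_\phi$ onto the pairs with parameter $\phi$.

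A test function is \emph{cuspidal} if its traces on properly induced representations vanish. Write $x\sim0$ if, for each basic $b$, the character of the part of $x$ at $b$ vanishes on cuspidal functions. The Bernstein centre preserves cuspidal functions. So this condition can be tested on each supercuspidal support separately, and it passes to $x_\phi$.

\begin{proposition}\label{local}
Let $x\in\mathscr K$, $g\in\W_E$ and $t\in\C$. Suppose that
\[T_Vx\sim\Theta,\qquad T_{V,g}\,x\sim\frac t\nu\,\Theta,\]
where $\Theta\in\mathscr K$ is supported at $b=1$ and its character is stable. Then $t=\tr V(\phi_\pi(g))$ for each supercuspidal $\pi$ with non-zero coefficient in $\Theta$.
\end{proposition}

\begin{proof}
Put $\phi=\phi_\pi$. Let $a_j$ be the distinct eigenvalues of $V(\phi(g))$, with multiplicities $d_j$.

\smallskip\noindent{\bf 1)} Regard $V$ as a vector bundle on the stack of parameters. On an \'etale neighbourhood of $\phi$ in the coarse moduli space, the characteristic polynomial of $g$ splits into coprime factors lifting the $(X-a_j)^{d_j}$. Over this neighbourhood $V=\bigoplus V_j$, with $V_j$ of rank $d_j$.

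A finite sheaf with parameter $\phi$ is killed by a power of the maximal ideal of $\phi$, and the category of such torsion objects is unchanged by this \'etale base change. So the spectral action \cite[\S X.1]{FS} gives commuting operators $T_{\wedge^iV_j}$ on $\mathscr K_\phi$, with
\begin{equation}\label{lambda}
 \sum_{i=0}^\nu T_{\wedge^iV}X^i=\prod_j\sum_{i=0}^{d_j}T_{\wedge^iV_j}X^i,\qquad T_{V,g}=\sum_ja_jT_{V_j}.
\end{equation}

\smallskip\noindent{\bf 2)} We show that these operators preserve $\sim$, by a deformation as in \cite[\S6.5]{HKW}. A finite virtual representation whose character vanishes on the elliptic set is a combination of properly induced ones \cite[App.~C]{HKW}. So it suffices to treat $A=i_{b!}\pi'$, where $b$ is not basic or $\pi'$ is properly induced.

Twist $\pi'$, or the inducing representation, by a non-constant one-parameter group of unramified characters trivial on the centre of $\mathsf G$. This puts $A$ in a family $A_z$, admissible over $\overline\Q_\ell[z^{\pm1}]$, with $A_1=A$. By \cite[\S\S IX.6--7]{FS}, the parameter of $A_z$ takes each value only finitely often.

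Choose a polynomial $P$ equal to $1$ at $a_j$ and to $0$ at the other eigenvalues. Let $\beta$ be the endomorphism of $T_{V^{\otimes i}}$ obtained by composing $P(g)^{\otimes i}$ with the antisymmetrizer. Let $b'$ be basic and $f$ a cuspidal function on $\mathsf G_{b'}(\Q_p)$. The trace of $\beta\times f$ on $i_{b'}^*T_{V^{\otimes i}}A_z$ is a Laurent polynomial in $z$. Only finitely many irreducible representations with the given central character have non-zero trace on $f$. So this polynomial vanishes for almost all $z$, hence at $z=1$. Its value there is the trace of $f$ on $i_{b'}^*T_{\wedge^iV_j}A$, as required. The same argument without $\beta$ applies to every $T_W$.

\smallskip\noindent{\bf 3)} Let $W$ be a representation of $\widehat{\mathsf G}$ with a central character. Take a finite class on a basic stratum whose character is stable on the elliptic set. By \cite[Thm.~6.5.2]{HKW}, $T_W$ transfers this elliptic character to the relevant inner form and multiplies it by $\pm\dim W$. The sign is the value of $W$ on the central element $2\rho(-1)$. With $\mathsf u=T_V/\nu$, such a class $y$ therefore satisfies
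\begin{equation}\label{rel}
 T_{\wedge^iV}\,y\sim\binom\nu i\mathsf u^iy,\qquad T_{V^\vee}\mathsf u\,y\sim\nu y .
\end{equation}

Modulo $\sim$, expand $\Theta$ in the orthogonal basis of elliptic tempered characters. By \cite{Ar1}, averaging over stable classes takes each basis element to a finite combination of basis elements. This projection is self-adjoint, so each basis element occurs in only finitely many of these combinations. Since $\Theta$ is stable, it is equivalent to the sum of the averages of its terms. This is a locally finite sum of classes $y$ as above. Hence \eqref{rel} holds for $\Theta$, and then for $\Theta_\phi$.

\smallskip\noindent{\bf 4)} Let $\mathcal A$ be the commutative algebra generated by the $T_{\wedge^iV_j}$ and $T_{V^\vee}$, modulo the annihilator of the class of $\Theta_\phi$. A matrix coefficient of $\pi$ shows that $\Theta_\phi\not\sim0$. So $\mathcal A\neq0$, and we may map it to a field. There $\mathsf u\ne0$ by \eqref{rel}, and
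\[\prod_j\sum_{i=0}^{d_j}T_{\wedge^iV_j}X^i=(1+\mathsf uX)^\nu .\]
As $\sum d_j=\nu$, the $j$th factor must be $(1+\mathsf uX)^{d_j}$. Hence $T_{V_j}=d_j\mathsf u$.

Applying $T_V$ to the hypothesis on $T_{V,g}\,x$ gives $T_{V,g}\Theta_\phi\sim t\,\mathsf u\,\Theta_\phi$. By \eqref{lambda}, we conclude that $t=\sum a_jd_j$.
\end{proof}

\subsection{The Shimura variety}\label{shim} Choose an inner form $G'$ of $G$ as follows. It is isomorphic to $G$ at all finite places except possibly $v_1$. It is compact modulo centre at all real places but one, where it is the Hermitian form attached to $\mu_0$. The freedom at $v_1$ removes the global obstruction.

The group $\Res_{k/\Q}G'$ has a Shimura datum whose associated representation of the dual group is $V$. Its Shimura varieties are proper of dimension $d$ over $k'$. They are of abelian type; for half-spin representations this uses that the derived group is a form of $\SO_{2n}$. Let $\mathbb H$ be the alternating sum of their cohomology groups with coefficients in $\xi$.

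Fix a large finite set $S$ of places. Let $\mathbb H_\Pi$ be the part of $\mathbb H$ which is spherical outside $S$, with the Hecke eigenvalues of $\Pi$. Let $f=f_pf^p$, where $f_p$ is arbitrary. We take $f^p$ to be Kottwitz's Euler--Poincar\'e function at $v_1$, and the idempotent of a sufficiently small level elsewhere.

The function at $v_1$ has vanishing non-elliptic and unstable orbital integrals, and it transfers to its analogue on $G$ up to a non-zero constant \cite{Ko}. Consequently $\tr(f\mid\mathbb H)$ is a non-zero constant times the elliptic part of the stable trace formula of $G$. That in turn equals the cuspidal trace on $G$, with Euler--Poincar\'e functions at $v_1$ and $\infty$; see \cite[\S6]{KS1}. At each level a Hecke operator outside $S$ isolates the eigenvalues of $\Pi$. It follows that
\[\Theta(f_p)=\tr(f_pf^p\mid\mathbb H_\Pi)\]
is stable. The coefficient of $\Pi_p$ in $\Theta$ is non-zero, because all contributions on $G$ have the same sign, as in Lemma~\ref{bc}.

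The same function kills the proper endoscopic terms in the stabilized Lefschetz formula of Kisin, Shin and Zhu \cite{KSZ}. As in \cite[\S8]{KS1} and \cite[\S9]{KS2}, we obtain
\begin{equation}\label{ksz}
\tr({\rm Frob}_w^j\times f\mid\mathbb H_\Pi)=\frac{q_w^{jd/2}}{\nu}\,\tr V\bigl(\phi_{\Pi_v}({\rm Frob}_w^j)\bigr)\,\Theta(f_p)
\end{equation}
for almost all $w$ and all large $j$. Both sides are finite sums of exponentials in $j$, so this holds for all $j$.

\subsection{The group $\GU_6$} Here we still have to construct $\rho_0$; the construction works for every coefficient prime. Let $K$ be the splitting field. By \S\ref{galois}~{\bf 1)}, a twist $\rho_K$ of the exterior cube of the representation attached to $\Pi^{\GL}$ satisfies \eqref{match} over $K$ at almost all places, and it is irreducible.

Take $f_p$ to be the idempotent of a small subgroup. The cohomology lies in degree $d$, and the traces at $v_1$ have one sign. So $g\mapsto\tr(g\times f\mid\mathbb H_\Pi)$ is a constant times the character of a non-zero semisimple representation $R$ of $\Gamma_k$. By \eqref{ksz}, $R|_{\Gamma_K}$ is a multiple of $\rho_K$. Hence $R=a\rho^+\oplus b\rho^-$, where $\rho^\pm$ are the two extensions of $\rho_K$.

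By \eqref{ksz} and Chebotarev's theorem, the characteristic polynomial of every $R(g)$ is an $(a+b)$th power. By Zariski density there is $g\notin\Gamma_K$ such that $\rho_K(g^2)$ has a simple eigenvalue. Indeed, the highest weight of $\wedge^3$ stays simple on a maximal torus of $\Sp_6$. The two square roots of this eigenvalue have multiplicities $a$ and $b$ in $R(g)$. So $ab=0$, and one of $\rho^\pm$ is the required $\rho_0$.

The image of $\rho_0$ normalizes $\wedge^3\SL_6$, so it preserves the symplectic form $(\ ,\ )$ up to scalars. The pairing $(x,\rho_0(c)y)$ satisfies \eqref{pol}. Up to a scalar it is the exterior cube of the symmetric pairing for $\Pi^{\GL}$, so it is symmetric. The other properties of a good system can be checked over $K$.

\subsection{The places above $p$} In all cases, \eqref{ksz} and Chebotarev's theorem now give
\begin{equation}\label{iso}
\tr(g\times f\mid\mathbb H_\Pi)=\frac{\tr\rho_0(g)}\nu\,\Theta(f_p)\qquad(g\in\Gamma_{k'}).
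\end{equation}

By \cite[Thm.~I]{DHKZ}, the Shimura variety with infinite level at $p$ is the fibre product, over an open substack of ${\rm Bun}_{\mathsf G}$, of the flag variety and an $\ell$-cohomologically smooth Igusa stack. In our case the map from the Igusa stack to that open substack is proper. Since $\ell\ne p$, the reductions modulo $\ell^n$ of a lattice in $\xi$ define local systems on the Igusa stack. Let $\mathcal F_n$ be their direct images. They carry the Hecke operators away from $p$.

Proper direct image preserves ULA sheaves, so the stalks of $\mathcal F_n$ are admissible \cite[\S IV.2, Thm.~V.7.1]{FS}. As in \cite{DHKZ}, base change identifies the cohomology of the Shimura variety with
\[i_1^*T_V\mathcal F_n[-d](-d/2),\]
compatibly with $\W_E$ and the Hecke operators. This complex has a finite filtration indexed by the strata.

We pass to $\ell$-adic coefficients one stratum at a time. Put
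\[\mathcal F_b=\varinjlim_{\mathsf K}\,R\varprojlim_n\,(i_b^*\mathcal F_n)^{\mathsf K},\]
where $\mathsf K$ runs over the open pro-$p$ subgroups of $\mathsf G_b(\Q_p)$. This is an admissible complex whose reductions are the $i_b^*\mathcal F_n$. The invariants of $i_1^*T_Vi_{b!}\mathcal F_b$ under an open pro-$p$ subgroup form a perfect complex, which is therefore the limit of its reductions. So, after inverting $\ell$,
\[\mathbb H=(-1)^d\sum_b\,[\,i_1^*T_Vi_{b!}\mathcal F_b\,](-d/2).\]

In each $\mathcal F_b$, take the generalized eigenspace for the Hecke eigenvalues of $\Pi$ outside $S$. Weight its constituents by the eigenvalues of $f^p$. Summing over $b$ and multiplying by $(-1)^d$ gives $x\in\mathscr K$. The only basic stratum which $T_Vx$ can meet is $b=1$. So \eqref{iso} says that
\[T_Vx\sim\Theta,\qquad T_{V,g}\,x\sim\frac{|g|^{d/2}\tr\rho_0(g)}{\nu}\,\Theta\qquad(g\in\W_E).\]
By \S\ref{shim}, Proposition~\ref{local} applies with $\pi=\Pi_p$. It gives
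\[|g|^{d/2}\tr\rho_0(g)=\tr V(\phi_{\Pi_p}(g))\qquad(g\in\W_E).\]
Parameters are compatible with products and restriction of scalars, so this is \eqref{match} above $p$. The proofs of Theorems~\ref{lgc} and~\ref{thm} are complete. \qed

\begin{thebibliography}{99}
\bibitem{Ar1} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
\bibitem{Ar2} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem{AS} M. Asgari and F. Shahidi, \emph{Image of functoriality for general spin groups}, Manuscripta Math. 144 (2014).
\bibitem{At} H. Atobe, \emph{On the uniqueness of generic representations in an $L$-packet}, IMRN (2017).
\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.
\bibitem{BC} D. Barbasch and D. Ciubotaru, \emph{Unitary equivalences for reductive $p$-adic groups}, Amer. J. Math. 135 (2013).
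\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).
\bibitem{CPSS} J. Cogdell, I. Piatetski-Shapiro and F. Shahidi, \emph{Stability of $\gamma$-factors for quasi-split groups}, J. Inst. Math. Jussieu 7 (2008).
\bibitem{CST} J. Cogdell, F. Shahidi and T.-L. Tsai, \emph{Local Langlands correspondence for $\GL_n$ and the exterior and symmetric square $\varepsilon$-factors}, Duke Math. J. 166 (2017).
\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem{De} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349, 1973.
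\bibitem{DS} T. Deng and D. She, \emph{Stability of the exterior cube $\gamma$-factors for $\GL(6)$}, arXiv:2606.28091.
\bibitem{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{Fu} C. Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, preprint.
\bibitem{GL} W. T. Gan and L. Lomel\'i, \emph{Globalization of supercuspidal representations over function fields and applications}, J. Eur. Math. Soc. 20 (2018).
\bibitem{GS} W. T. Gan and G. Savin, \emph{The local Langlands conjecture for $G_2$}, Forum Math. Pi 11 (2023).
\bibitem{GT} W. T. Gan and S. Takeda, \emph{The local Langlands conjecture for $\GSp(4)$}, Ann. of Math. 173 (2011).
\bibitem{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
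\bibitem{Ha} D. Hansen, \emph{Excursion operators and the stable Bernstein center}, preprint.
\bibitem{HKW} D. Hansen, T. Kaletha and J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem{Har} M. Harris, \emph{The local Langlands conjecture for $\GL(n)$ over a $p$-adic field, $n<p$}, Invent. Math. 134 (1998).
\bibitem{HK} V. Heiermann and Y. Kim, \emph{On the generic local Langlands correspondence for $\GSpin$ groups}, arXiv:1312.6482.
\bibitem{He} G. Henniart, \emph{Correspondance de Langlands et fonctions $L$ des carr\'es ext\'erieur et sym\'etrique}, IMRN (2010).
\bibitem{HL} G. Henniart and L. Lomel\'i, \emph{Asai cube $L$-functions and the local Langlands correspondence}, arXiv:1701.01516.
\bibitem{KSZ} M. Kisin, S. W. Shin and Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381.
\bibitem{Ko} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
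\bibitem{KS1} A. Kret and S. W. Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. 25 (2023).
\bibitem{KS2} A. Kret and S. W. Shin, \emph{Galois representations for even general special orthogonal groups}, arXiv:2010.08408.
\bibitem{La1} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).
\bibitem{La2} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, International Press, 2011.
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
\bibitem{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem{PT} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
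\bibitem{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem{Sh1} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).
\bibitem{Sh2} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, AMS Colloq. Publ. 58, 2010.
\bibitem{Shk} D. Shankman, \emph{Local Langlands correspondence for Asai $L$-functions and epsilon factors}, preprint.
\bibitem{She} D. She, \emph{Local Langlands correspondence for the twisted exterior and symmetric square $\epsilon$-factors of $\GL_n$}, arXiv:1910.02525.
\end{thebibliography}

\end{document}
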